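\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\dP}{\check{\mathcal P}}
\newcommand{\dM}{\check M}
\newcommand{\dG}{\check G}
\newcommand{\tC}{\tilde C}
\newcommand{\ty}{\tilde y}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
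\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cHom}{{\mathcal H}om}
\newcommand{\cExt}{{\mathcal E}xt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\title{Duality of Hitchin fibrations via positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Away from the discriminant, the Hitchin fibrations of Langlands dual groups are related by a
Fourier--Mukai equivalence. We prove that this equivalence extends over the whole elliptic locus,
for every semisimple group (in genus two we exclude factors of type $A_1$). Previously this was
known in type $A$. We also show that the Poincar\'e line bundle extends to a maximal
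Cohen--Macaulay sheaf over the entire Hitchin base, as long as the Higgs bundle for the dual group
is stable.

The sheaf is obtained by reducing the kernel of the geometric Langlands equivalence modulo $p$.
The same argument gives the geometric Langlands equivalence for crystalline $\D$-modules over the
elliptic locus, in all sufficiently large characteristics.
\end{abstract}

\maketitle

\section{Introduction}

The classical limit of geometric Langlands duality should be an equivalence between derived
categories of coherent sheaves on the stacks $M$, $\dM$ of Higgs bundles on a curve $C$ for two
Langlands dual groups $G$, $\dG$. These stacks are fibered over a common Hitchin base $B$, and the
equivalence should be a fiberwise Fourier--Mukai transform.

Donagi and Pantev \cite{DP}, following Hausel and Thaddeus \cite{HT} in type $A$, established this
away from the discriminant. There the fibers are essentially dual abelian varieties, and the kernel
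is the Poincar\'e line bundle $\cL$. For $GL_n$, Arinkin \cite{Ar} showed that $\cL$ extends to a
maximal Cohen--Macaulay sheaf over the elliptic locus, where the spectral curve is integral, and
that the extension still defines an equivalence. His construction rests on Haiman's theorem on the
isospectral Hilbert scheme of a surface, which has no known substitute for other groups.

Here we prove both statements for an arbitrary semisimple group (Theorem \ref{main}). The
Cohen--Macaulay property is obtained over the entire Hitchin base, nilpotent cone included,
provided the $\dG$-Higgs bundle is stable. No Hilbert schemes are used. We deduce these statements
about the classical limit from the de~Rham geometric Langlands equivalence, now a theorem
\cite{GLC}, by passing through characteristic $p$.

The mechanism is as follows. The equivalence of \cite{GLC} provides a coherent family of holonomic
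Hecke eigensheaves parametrized by irreducible local systems. Such a family is Cohen--Macaulay, in
the sense that its dual lives in one degree. In characteristic zero this says little about the
classical limit, because the associated graded of a holonomic module need not be Cohen--Macaulay.
In characteristic $p$ one does not have to take the associated graded: a $\D$-module already
\emph{is} a twisted sheaf on the cotangent bundle, and the stack of local systems already is a
twisted form of $\dM$. So the reduction of our family is a twisted Cohen--Macaulay sheaf. The Hecke
property identifies it with the reflexive extension of $\cL$, up to a twisted line bundle. Hence
that extension is Cohen--Macaulay for almost all $p$, and therefore in characteristic zero. The
equivalence then follows by an adaptation of Arinkin's support argument.

The plan of proving a Langlands-type statement modulo $p$ by means of \cite{BB}, and then returning
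to characteristic zero, is due to Bezrukavnikov and Travkin \cite{BT}. They used it to quantize the
Hitchin system of $GL_n$; we go in the opposite direction. A related model is the construction of
McKay equivalences in \cite{BK}. That duality for holonomic modules controls the purity of their
reductions was observed by Bitoun \cite{Bi}. In characteristic $p$, the de~Rham equivalence was
known for $GL_n$ with smooth \cite{BB} or integral \cite{Gr} spectral curves, and for general $G$
away from the discriminant \cite{CZ2}. For large $p$ we extend it to the elliptic locus. As for the
classical limit, the theorem of \cite{Ar} has been carried over to reduced spectral curves
\cite{MRV} and to $SL_n$, $PGL_n$ \cite{FHR,GS}, and Toda \cite{T1,T2} proves the conjecture of
\cite{PT} in type $A$ on open sets larger than the elliptic locus. Beyond type $A$, the closest
results known to us are \cite{AF,Li}. They give fully faithful functors whose kernel is a line
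bundle, one of the two fibrations being replaced by a smooth group over the base.

We do not prove an equivalence outside the elliptic locus, where the categories have to be modified
\cite{PT}. We treat Hecke symmetry of the classical kernel only at points where the Higgs field is
regular semisimple, and our bound on $p$ is not effective.

\bigskip

One technical comment is in order. The facts about singular Hitchin fibers that we need are
collected in Appendix \ref{app}. Several are quoted from \cite{N}, where the ground field is finite
and the twisting line bundle has large degree. The quoted statements concern the structure of
individual fibers, and they hold with the same proofs for the canonical bundle over $\CC$.

\section{Notations and statement of the main result}\label{not}

The ground field is $\CC$ unless stated otherwise. Let $C$ be a smooth connected projective curve
of genus $g\geq 2$ with canonical bundle $\omega$, and fix $\omega^{1/2}$. Let $G$ be a connected
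semisimple group. \emph{If $g=2$ we assume that $G$ has no factor of type $A_1$.} Let $T$ be a
maximal torus, $\Lambda\subset\ft$ its cocharacter lattice, $W$ the Weyl group, and
$d=(g-1)\dim G$. We write $\Bun$ for the stack of $G$-bundles and $\Loc$ for the stack of
$\dG$-bundles with a connection.

Let $M=T^*\Bun$ be the stack of pairs $(E,\phi)$ with $\phi\in H^0(C,\fg^*_E\otimes\omega)$, and
let $\dM$ be the stack of $\dG$-Higgs bundles. Since $\check\ft=\ft^*$, both have a Hitchin map $h$
to the same affine space $B=\Gamma(C,(\ft^*\otimes\omega)/W)$ of dimension $d$. Their connected
components are denoted by $M^\alpha$, $\alpha\in\pi_1(G)$, and $\dM^\beta$, $\beta\in\pi_1(\dG)$.

Let $\tC\to C\times B$ be the universal cameral cover and $\tC^\rs$ the open set where it is
\'etale. A point $\ty\in\tC_b$ over $y\in C$ is an element of $\ft^*\otimes\omega_y$, so
$\nu\in\Lambda$ gives a covector $\langle\nu,\ty\rangle\in T^*_yC$. Let $B_\sm\subset B$ be the
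open set of sections transversal to the discriminant. The \emph{elliptic} (or anisotropic) locus
$B_\el\supset B_\sm$ is the complement of the images of the Hitchin bases of the proper Levi
subgroups. A subscript $\el$ denotes restriction to $B_\el$.

A Higgs bundle or a local system is \emph{stable} if, for every compatible reduction to a maximal
proper parabolic subgroup, the adjoint bundle of the reduction has negative degree. The stable loci
$\dM^\st$, $\Loc^\st$ are smooth Deligne--Mumford stacks of finite type. We have
$\dM_\el\subset\dM^\st$. Over $\CC$ a local system is stable if and only if it is irreducible.

The Picard stack $\cP\to B$ of torsors under the regular centralizer acts on $M$. The Kostant
section identifies $\cP$ with the open substack of everywhere regular Higgs fields. Likewise
$\dP\subset\dM$. A point $\ty\in\tC^\rs_b$ identifies the regular centralizer with $T$ near $y$.
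Modification by the $T$-bundle $\cO(\mu y)$, $\mu\in\Lambda$, then defines a smooth map
\[ t_\mu\colon M\times_B\tC^\rs\to M .\]
On the dual side $\mu$ is a character of $\check T$. It attaches a line bundle $\ell_\mu$ on
$\tC_b$ to each $\ell\in\dP_b$, and an eigenline bundle $z_\mu$ on $\tC_b^\rs$ to each $z\in\dM_b$.
We have $(\ell z)_\mu=\ell_\mu\otimes z_\mu$.

We recall the duality theorem of \cite{DP} and \cite[\S3]{CZ2}. Over $B_\sm$ we have $M=\cP$ and
$\dM=\dP$, and each $M_b^\alpha$ is a $Z(G)$-gerbe over a torsor under an abelian variety. There is
a bimultiplicative line bundle $\cL$ on $\cP\times_{B_\sm}\dP$ which makes these Picard stacks dual
to each other. In particular, the weights of $\cL$ match the components of either side bijectively
with the characters of the center on the other side. The integral functor with kernel $\cL$ is an
equivalence, and $\cL$ is normalized by
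\begin{equation}\label{AJ}
(t_\mu\times\id)^*\cL\cong\cL\otimes\ell_\mu\qquad\text{on }\
\cP\times_{B_\sm}\tC^\rs\times_{B_\sm}\dP .
\end{equation}
The stack $M\times_B\dM$ is a normal local complete intersection, and $\cL$ extends to a reflexive
sheaf $\bL$ of rank one on it, uniquely up to isomorphism (Lemma \ref{ext}).

Over a field of characteristic $p$, the $p$-curvature gives a map $h_p\colon\Loc\to B^{(1)}$ to the
Frobenius twist of $B$. Crystalline $\D$-modules on $\Bun$ are twisted sheaves on $M^{(1)}$, see
\S\ref{azu}. We put $\Loc_\el=h_p^{-1}(B_\el^{(1)})$, and let $\D_\el\text{-mod}_{coh}$ be the
category of coherent twisted sheaves on $M_\el^{(1)}$.

\begin{Thm}\label{main}
\begin{enumerate}
\item[(a)] The sheaf $\bL$ is maximal Cohen--Macaulay on $M\times_B\dM^\st$, and flat over
$\dM^\st$.
\item[(b)] The integral functor with kernel $\bL$ is an equivalence
\[ \Phi\colon D^b(\Coh(\dM_\el))\xrightarrow{\ \sim\ }D^b(\Coh(M_\el)). \]
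For every $b\in B_\el$ the same kernel gives $D^b(\Coh(\dM_b))\cong D^b(\Coh(M_b))$.
\item[(c)] There is a number $p_0$, depending only on $g$ and the root datum of $G$, such that for
every curve of genus $g$ over an algebraically closed field of characteristic $p>p_0$ there is an
equivalence
\[ D^b(\Coh(\Loc_\el))\xrightarrow{\ \sim\ }D^b(\D_\el\text{\rm -mod}_{coh}) \]
linear over $B_\el^{(1)}$. Its kernel is the reduction of the family of Hecke eigensheaves for a
lift of the curve to characteristic zero.
\end{enumerate}
\end{Thm}

We construct the family of eigensheaves in \S\ref{hecke} and identify its reduction in
\S\ref{charp}. Parts (a) and (b) are proved in \S\ref{char0}, and part (c) in \S\ref{end}.

\section{Hecke functors and families of eigensheaves}\label{hecke}

We use the geometric Langlands theorem in the following form. The choice of $\omega^{1/2}$
identifies half-twisted $\D$-modules on $\Bun$ with ordinary ones.

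\begin{Thm}[\cite{GLC}, \cite{FR}]\label{glc}
There is an equivalence of DG categories
$\mathbb L\colon D(\Bun)\to\mathrm{IndCoh}_{\mathrm{Nilp}}(\Loc)$ with the following properties.
\begin{enumerate}
\item[(i)] For a representation $V$ of $\dG$, the Hecke functor $H_V\colon D(\Bun)\to
D(\Bun\times C)$ corresponds to tensoring with the universal local system $V_{\mathrm{univ}}$.
\item[(ii)] For an irreducible $\sigma\colon\Spec\CC\to\Loc$, the object
$\F_\sigma=\mathbb L^{-1}(\sigma_*\CC)$ is a holonomic $\D$-module with nilpotent singular support.
The component of the nilpotent cone which meets the Kostant section has multiplicity one in its
characteristic cycle.
\item[(iii)] The decomposition of $D(\Bun)$ by characters of $Z(G)$ corresponds to the
decomposition by components of $\Loc$. The decomposition by components of $\Bun$ corresponds to the
decomposition by characters of $Z(\dG)$.
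\end{enumerate}
\end{Thm}

We have absorbed a constant cohomological shift into $\mathbb L$. For the first assertion of (ii)
see \cite{FR} and \cite[I, \S6]{GLC}. The second holds because the first Whittaker coefficient of
$\F_\sigma$ is $\Gamma(\Loc,\sigma_*\CC)=\CC$ up to shift, and its Euler characteristic computes
the multiplicity in question \cite[\S1.4]{FR}. Property (iii), for which see \cite[IV, V]{GLC}, is
needed only in \S\ref{end}.

By a \emph{chart} we mean a pair consisting of a smooth map $X\to\Bun$ and an \'etale map
$S=\Spec A\to\Loc^\st$, with $X$ and $S$ affine varieties.

\begin{Prop}\label{family}
There is a coherent $\D_\Bun\boxtimes\cO_{\Loc^\st}$-module $\F$, flat over $\Loc^\st$, with fibers
$\F_\sigma$ and with $H_V(\F)\cong\F\boxtimes_{\Loc^\st}V_{\mathrm{univ}}$ for all $V$. On every
chart,
\begin{equation}\label{cm}
\Ext^i_{\D_X\otimes A}(\F,\D_X\otimes A)=0\qquad\text{for } i\neq\dim X .
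\end{equation}
\end{Prop}

\begin{proof}
Let $\gamma\colon S\to\Loc\times S$ be the graph of $S\to\Loc$. Irreducible local systems are the
stable points in the GIT presentation of $\Loc$ \cite{Si}, so $\gamma$ is finite. Its image lies in
the smooth open substack $\Loc^\st\times S$. Hence $\gamma_*\cO_S$ is a perfect complex, and it
defines a compact object of $\mathrm{IndCoh}_{\mathrm{Nilp}}(\Loc)\otimes A\text{-mod}$. Put
$\F_S=(\mathbb L^{-1}\otimes\id)(\gamma_*\cO_S)$. This is functorial in $S$, its derived fibers are
the $\F_\sigma$, and it has the Hecke property by (i) and the projection formula.

Being compact, $\F_S$ is built by finitely many cones and retracts from objects $\G\otimes A$ with
$\G\in D(\Bun)$ compact. Such a $\G$ has bounded coherent cohomology on $X$ \cite{DG}. So on a
chart, $\F_S$ is a bounded complex of finitely generated $\D_X\otimes A$-modules.

We claim that if $\G$ is any such complex whose derived fibers at closed points of $S$ lie in
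degree $0$, then $\G\otimes^L_AN$ lies in degree $0$ for every finitely generated $A$-module $N$.
By Noetherian induction we may take $N=A/\mathfrak p$ with $\mathfrak p$ prime, and assume the
claim for modules with smaller support. Let $H^i$ be the cohomology of $\G\otimes^L_AN$. Generic
freeness holds for finitely generated $\D_X\otimes N$-modules, as one sees from a good filtration.
So there is $0\neq f\in N$ such that all $H^i[f^{-1}]$ are free over $N[f^{-1}]$. Looking at a
closed fiber, we find that $H^i$ is killed by a power of $f$ for $i\neq0$. But
$\G\otimes^L_AN/fN$ lies in degree $0$, so $f$ acts surjectively on these $H^i$. Hence they vanish.

The claim shows that $\F_S$ is a module, flat over $A$. The ring $\D_X\otimes A$ has finite global
dimension, so $R\mathrm{Hom}(\F_S,\D_X\otimes A)[\dim X]$ is again bounded and coherent. Its
derived fibers are the duals of the holonomic modules $\F_\sigma$. Applying the claim to it gives
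\eqref{cm}.
\end{proof}

Next we put the Hecke property in a form which can be reduced modulo $p$. Call $\mu\in\Lambda$
\emph{admissible} if its pairings with the simple roots are positive and pairwise distinct. For
such a $\mu$, let $\Pi\subset\Lambda$ be the set of weights of the irreducible $\dG$-module
$V^\mu$.

Let $\overline\cH$ be the stack of modifications $(E,y,E')$ of type at most $\mu$. Both of its
projections to $\Bun\times C$ are locally trivial fibrations whose fibers are Schubert varieties in
the affine Grassmannian. Let $\cH\to\overline\cH$ be the functorial resolution of singularities. It
commutes with smooth morphisms and is equivariant on the fibers. Therefore the maps
\[ q\colon\cH\to\Bun\times C,\qquad a\colon\cH\to\Bun \]
which remember $(E,y)$ and $E'$ are smooth, and $q$ is projective.

We fix two signs. Composing $\mathbb L$ with the Chevalley involution if necessary, we let the
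modification $E'=E(\mu y)$ of a $T$-bundle correspond to the highest weight $\mu$. We choose the
sign of the identification $M=T^*\Bun$ so that $\phi\in H^0(\ft^*\otimes\omega)$ pulls back to
$\langle\mu,\phi\rangle$ under $y\mapsto E(\mu y)$.

By the equivariant decomposition theorem, the direct image of the $\D$-module $\cO_\cH$ to
$\overline\cH$ is the sum of $\mathrm{IC}_\mu$ and shifts of $\mathrm{IC}_\nu$ with $\nu<\mu$.
Writing $a^*$ for the exact smooth pull-back and $q_+$ for the derived direct image, we get
\begin{equation}\label{eigen}
H^0(q_+a^*\F)\cong\F\boxtimes_{\Loc^\st}V_{\mathrm{univ}} .
\end{equation}
Here $V$ is a representation with set of weights $\Pi$, in which the weights in $W\mu$ have
multiplicity one.

Let $\Sigma\subset T^*\cH$ be the scheme-theoretic intersection of the covectors pulled back by $a$
and those pulled back by $q$. It maps to $M$ and to $M\times T^*C$. Let $\tC^\mu\subset\tC^\rs$ be
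the open set where the covectors $\langle\nu,\ty\rangle$, $\nu\in\Pi$, are pairwise distinct. Let
$\Omega\subset M\times T^*C$ be the open set of $(m,y,\eta)$ such that the points
$\ty\in\tC_{h(m)}$ over $y$ lie in $\tC^\mu$, and $\eta\neq\langle\nu,\ty\rangle$ for
$\nu\in\Pi\setminus W\mu$. The next computation is essentially standard, compare \cite{NY}.

\begin{Lem}\label{conormal}
\begin{enumerate}
\item[(a)] If $(m,y,\eta)$ is in the image of $\Sigma$ and $\ty\in\tC_{h(m)}$ lies over $y$, then
$\eta\in\langle\Pi,\ty\rangle$.
\item[(b)] The preimage of $\Omega$ in $\Sigma$ is isomorphic to $M\times_B\tC^\mu$. Its map to
$\Omega$ is the closed embedding $(m,\ty)\mapsto(m,y,\langle\mu,\ty\rangle)$, and its map to $M$ is
$t_\mu$.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose $a^*\phi'=q^*(\phi,\eta)$ at a point lying over a modification of type $\nu\leq\mu$. By
equivariance, every tangent vector to the stratum of type $\nu$ lifts to that point. So the same
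equality holds on the stratum.

On the directions in the stratum with $E$ and $y$ fixed, $a^*\phi'$ is the residue pairing with the
polar part of $\phi'$ relative to $E$. Hence $\phi'$ is regular on $E$. The directions with only
$y$ fixed then give $\phi'=\phi$. Trivialize $E$ near $y$ so that $E'=E(\nu y)$. Moving $y$, we
find $\eta=\langle\nu,\phi(y)\rangle$. Identify $\fg^*$ with $\fg$. As $\phi$ is regular on both
bundles, $\phi(y)$ lies in a parabolic subalgebra whose Levi factor is the centralizer of $\nu$.
Therefore $\eta=\langle w\nu,\ty\rangle$ for some $w\in W$, which proves (a).

Over $\Omega$ this forces $\nu=\mu$, and over the open stratum the resolution is an isomorphism.
There the description by polar parts is valid in families. It shows that the fiber of $\Sigma$ over
$(m,y)$ is the zero scheme of the vector field defined by $\phi$ on the orbit $\Gr^\mu$. When
$\phi(y)$ is regular semisimple, this scheme is reduced and consists of the $|W|$ modifications
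$t_\mu(m,\ty)$. At such a point $\eta=\langle\mu,\ty\rangle$, and (b) follows.
\end{proof}

\begin{Lem}\label{weights}
There are finitely many rational hyperplanes in $\ft^*$ with the following property. If $\xi$
avoids them and $\langle\Pi,\xi\rangle\subset\langle\Pi,\xi'\rangle$, then $\xi'\in W\xi$.
\end{Lem}

\begin{proof}
We may assume the numbers $\langle\nu,\xi\rangle$, $\nu\in\Pi$, distinct. Then there is a
permutation $\tau$ of $\Pi$ with $\langle\nu,\xi\rangle=\langle\tau\nu,\xi'\rangle$. If some linear
relation among the $\tau\nu$ fails for the $\nu$, then $\xi$ lies in a rational hyperplane
depending only on $\tau$. Otherwise $\tau$ is linear, and it suffices to show $\tau\in W$.

The vertices of the convex hull of $\Pi$ form the orbit $W\mu$, so we may assume $\tau\mu=\mu$. The
edges at $\mu$ join it to the points $s_i\mu$, where $s_i$ are the simple reflections. By
admissibility, distinct edges contain different numbers of points of $\Pi$. Hence $\tau$ fixes
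every $s_i\mu$, and $\tau=\id$.
\end{proof}

\section{The eigensheaves in the case $\operatorname{char}k=p>0$}\label{charp}

\subsection{Twisted sheaves}\label{azu}
Let $k$ be algebraically closed of characteristic $p$, with $p$ large. We recall the formalism of
\cite[\S3]{BB}. For a smooth variety $X$ of dimension $n$, the crystalline differential operators
$\D_X$ form an Azumaya algebra of rank $p^{2n}$ on $T^*X^{(1)}$. For a smooth map $f\colon Z\to X$,
the transfer bimodule is a Morita equivalence between the pull-backs of $\D_Z$ and $\D_X$ to
$N_f=(Z\times_XT^*X)^{(1)}\subset T^*Z^{(1)}$. Up to fixed Morita equivalences, $f^*$ is pull-back
to $N_f$ followed by the closed embedding, and $f_+$ is derived restriction to $N_f$ followed by
derived direct image. By descent, these algebras define a $\Gm$-gerbe on $M^{(1)}$, and a
$\D$-module on $\Bun$ is a sheaf on $M^{(1)}$ twisted by this gerbe. A twisted line bundle is the
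same as a splitting.

Let $\G$ be a coherent $\D_X$-module with a good filtration. Its Rees module is a conic flat
degeneration of $\G$, as a coherent sheaf on $T^*X^{(1)}$, to $\mathrm{Fr}_*\gr\G$. So the two have
supports of the same dimension. Suppose this dimension is $n$, and the twisted sheaf $\G$ has the
same length $r$ along all $n$-dimensional components. Then the $\cO$-module $\G$ has lengths
$p^nr$, while $\mathrm{Fr}_*$ multiplies $n$-dimensional cycles by $p^n$. We conclude that
\begin{equation}\label{divides}
r\text{ divides every multiplicity in the characteristic cycle of }\G .
\end{equation}

\emph{For the rest of this section $M$, $\dM$, $B$, $\tC$, $\dP$, $\bL$ over $k$ refer to the curve
$C^{(1)}$.} An element $\ell\in\dP$ acts on $\Loc$ by twisting with its Frobenius pull-back,
endowed with the Cartier connection. We use the nonabelian Hodge theorem of
\cite[Theorem 3.12]{CZ1}, in the refined form of \cite{HZ}: \'etale locally on $B$ there is a
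$\dP$-equivariant isomorphism
\begin{equation}\label{naht}
\dM\cong\Loc
\end{equation}
over $B$ which identifies the semistable loci. It also identifies the stable loci. Indeed, a
semistable object is stable exactly when every map from $\mathbb A^1/\Gm$ to the semistable locus
sending $1$ to that object is trivial on the stabilizer of $0$.

\subsection{Reduction modulo $p$}
Fix finitely many admissible coweights $\mu$ representing all classes in $\pi_1(G)$. Let
$U\subset\Bun$ be any open substack of finite type such that $M_U=T^*U$ contains $M_\el$. Let $U^+$
be a larger one, containing all modifications of the chosen types of bundles in $U$.

Choose a finitely generated subring $R\subset\CC$ and models over $R$ of $C$, of $\F$ on
$U^+\times\Loc^\st$, of $\bL$ on $M_U\times_B\dM^\st$, and of the resolutions $\cH$ and the
isomorphisms \eqref{AJ}, \eqref{eigen} over $U$. A statement holds \emph{for almost all $k$} if,
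after inverting a nonzero element of $R$, it holds for every homomorphism from $R$ to an
uncountable algebraically closed field $k$ of positive characteristic.

The Harder--Narasimhan types of bundles underlying semistable Higgs bundles or local systems are
bounded in terms of $g$ and $G$, and stability is a constructible condition. So for almost all $k$
the models of $\Loc^\st$, $\dM^\st$, $M_\el$ reduce to the stacks of the same name. By
constructibility, for almost all $k$ the sheaf $\bL$ stays reflexive, the duality over $B_\sm$
persists, and Lemmas \ref{conormal}, \ref{weights}, \ref{delta} hold on the finite type stacks in
question. The proofs of Lemmas \ref{ext} and \ref{count} then apply over $k$ as well.

\begin{Lem}\label{spread}
For almost all $k$ the reduction of $\F$ has the following properties.
\begin{enumerate}
\item[(a)] On a chart with $n=\dim X$ it is a Cohen--Macaulay sheaf of pure codimension $n$ on
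$T^*X^{(1)}\times S$, flat over $S$.
\item[(b)] There is a dense open $\Loc^\circ\subset\Loc^\st$ such that for each of its geometric
points $\sigma$ we have $H^0(q_+a^*\F_\sigma)\cong\F_\sigma\boxtimes V_\sigma$ on $U\times C$, and
the characteristic cycle of $\F_\sigma|_U$ has a component of multiplicity one.
\end{enumerate}
\end{Lem}

\begin{proof}
It is enough to consider finitely many charts.

(a) Spread out a finite projective resolution of $\F$. By generic freeness, its cohomology and that
of its dual are free over a localization of $R$. Hence \eqref{cm} holds over $k$. Since $\D_X$ is
Azumaya, this means that $\cExt^i_\cO(\F,\cO)=0$ on $T^*X^{(1)}\times S$ for $i\neq n$, which is
the first assertion.

Over $\CC$, stratify $S$ so that on each stratum $\F$ has a good filtration whose associated graded
is flat over the stratum. By holonomicity the fibers of these graded sheaves have dimension at most
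$n$, and this bound survives reduction. By \S\ref{azu}, the support of $\F$ over $k$ has fibers of
dimension at most $n$ over $S$. So a regular system of parameters on $S$ is a regular sequence on
the Cohen--Macaulay sheaf $\F$, and $\F$ is flat.

(b) As $q$ is projective, the cohomology modules of $q_+a^*\F$ are coherent over $\D\otimes\cO_S$
already over $R$. On a dense open subset of the model of $S$, these modules, $\F$ itself, and
$\gr\F$ for a fixed good filtration are all flat over $S$. There the relative \v Cech--de~Rham
complex shows that $H^0(q_+a^*\F)$ commutes with base change, and so does $\gr\F$. The existence of
an $n$-dimensional component of multiplicity one in a fiber of $\gr\F$ is a constructible
condition. It holds in characteristic zero by Theorem \ref{glc}(ii), because $U$ contains the
bundle underlying the Kostant section.
\end{proof}

From now on $k$ is as above and $\F$ denotes the reduction. The map $h_p$ is flat by \eqref{naht}.
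So we can shrink $\Loc^\circ$ to ensure that, for $\sigma\in\Loc^\circ$, the point $b=h_p(\sigma)$
lies in $B_\sm$, the set $\tC^\mu_b$ is dense in $\tC_b$, and a general point of $\tC_b$ avoids the
hyperplanes of Lemma \ref{weights}.

The $\D_C$-module $V_\sigma$ has support $\{\langle\nu,\ty\rangle:\nu\in\Pi,\ \ty\in\tC_b\}$. Let
$\E_\sigma$ be its part on the curve $\tC^\mu_b$, embedded by $\ty\mapsto\langle\mu,\ty\rangle$.
This is the eigenline of the $p$-curvature for the weight $\mu$, so it is a twisted line bundle on
$\tC_b^\mu$. By the definition of the action of $\dP$,
\begin{equation}\label{twist}
\E_{\ell\sigma}\cong\ell_\mu\otimes\E_\sigma .
\end{equation}

\begin{Prop}\label{rankone}
For a geometric point $\sigma$ of $\Loc^\circ$ and $b=h_p(\sigma)$, the module $\F_\sigma|_U$ is a
twisted line bundle on $M_b$, and
\begin{equation}\label{abel}
t_\mu^*\F_\sigma\cong\F_\sigma\boxtimes\E_\sigma\qquad\text{on } M_b\times\tC_b^\mu ,
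\end{equation}
for an identification of the twistings which does not depend on $\sigma$. Moreover, $\F$ is a
twisted maximal Cohen--Macaulay sheaf of rank one on $M_U\times_B\Loc^\st$.
\end{Prop}

\begin{proof}
By \S\ref{azu}, the support of $q_+a^*\F_\sigma$ is contained in the image of $\Sigma$. Let
$m\in M_U$ lie in the support of $\F_\sigma$. Take a general point $y$ of the curve, and points
$\xi\in\tC_b$, $\xi'\in\tC_{h(m)}$ above it. For each $\nu\in\Pi$ the point
$(m,y,\langle\nu,\xi\rangle)$ lies in the support of $\F_\sigma\boxtimes V_\sigma$. Lemmas
\ref{spread}(b) and \ref{conormal}(a) give $\langle\Pi,\xi\rangle\subset\langle\Pi,\xi'\rangle$, so
$\xi'\in W\xi$ by Lemma \ref{weights}. Thus $h(m)=b$, and $\F_\sigma|_U$ is supported
set-theoretically on $M_b$. Let $r_\alpha\geq0$ be its length along $M_b^\alpha$.

Now restrict to $\Omega$. The stack $\Sigma$ is cut out in $\cH^{(1)}\times_{\Bun^{(1)}}M$, which
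is smooth over $M$, by $\dim\Gr^\mu$ equations. By Lemma \ref{conormal}(b), over $\Omega$ it is
itself smooth over $M$ and has exactly this codimension. Hence the derived restriction in the
definition of $q_+$ has no higher terms, and $q_+a^*\F_\sigma|_\Omega$ is the sheaf
$t_\mu^*\F_\sigma$ on $M_U\times_B\tC^\mu$. Comparing with $\F_\sigma\boxtimes V_\sigma$ gives
\eqref{abel}, at first as an isomorphism of sheaves supported on $M_b\times\tC_b^\mu$.

It follows that $r_{\alpha+\mu}=r_\alpha$ for each of our coweights. So all $r_\alpha$ equal one
number $r$, and $r=1$ by \eqref{divides} and Lemma \ref{spread}(b). By Lemma \ref{spread}(a) the
sheaf $\F_\sigma$ is Cohen--Macaulay of pure dimension $d$. Having generic length one, it is killed
by the ideal of $M_b$. As $M_b$ is smooth, it is invertible there.

Finally, by flatness all associated points of $\F$ lie over generic points of $\Loc^\st$. Applying
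what we have proved to the geometric generic points, we see that $\F$ is killed by the ideal of
$M_U\times_B\Loc^\st$ and has rank one on every component of that stack.
\end{proof}

\begin{Prop}\label{compare}
Identify $\Loc$ with $\dM$ \'etale locally on $B$ by \eqref{naht}. Then $\F\cong\bL\otimes\Q$ for a
twisted line bundle $\Q$ on $M_U\times_B\dM^\st$. \'Etale locally on $B_\el$, the restriction of
$\Q$ to $M^\alpha\times_B\dM^\beta$ is the exterior product of a twisted line bundle on $M^\alpha$
and a line bundle on $\dM^\beta$.
\end{Prop}

\begin{proof}
Put $\Q=\cHom(\bL,\F)$. This twisted sheaf is reflexive of rank one, so it is invertible wherever
the stack is smooth. Fix $\alpha$, $\beta$, and take the chosen $\mu$ whose class in $\pi_1(G)$ is
trivial.

Let $b$ be general and fix $z_0\in\dM_b^\beta\cap\Loc^\circ$. For $z\in\dM_b^\beta$ consider the
untwisted line bundle $\N_z=\Q_z\otimes\Q_{z_0}^{-1}$ on $M_b^\alpha$. It is algebraically trivial.
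By duality, $\N_z\cong\cL_\ell|_{M_b^\alpha}$ for some $\ell\in\dP_b$. If $z\in\Loc^\circ$, then
\eqref{AJ}, \eqref{twist} and \eqref{abel} give
\[ t_\mu^*\N_z\cong\N_z\boxtimes\cO\qquad\text{on } M_b^\alpha\times\tC_b^\mu .\]
By \eqref{AJ} again, $\ell_\mu$ is trivial on $\tC_b^\mu$. There are only countably many such
$\ell$, by Lemma \ref{count}. Thus the morphism $z\mapsto\N_z$ from the irreducible stack
$\dM_b^\beta$ to $\Pic^0(M_b^\alpha)$ takes countably many values on a dense open set. As $k$ is
uncountable, it is constant. So the class of $\Q_z|_{M_b^\alpha}$ does not depend on
$z\in\dM_b^\beta$.

\'Etale locally on $B_\el$, choose a section of $\dP\cap\dM^\beta$. The stack $M_\el\times_B\dP$ is
smooth, so restricting $\Q$ along this section gives a twisted line bundle $\N_1$ on $M^\alpha$. By
the see-saw principle, $\Q\otimes\N_1^{-1}$ is trivial over a dense open substack of $\dM^\beta$.
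By Lemma \ref{ext}(a) it is the pull-back of a line bundle on $\dM^\beta$. This proves the second
assertion.

In particular $\Q$ is invertible over $B_\el$. By Lemma \ref{ext}(b), it is therefore invertible
outside a closed subset of codimension at least $4$. A complete intersection local ring of
dimension at least $4$ is parafactorial \cite[XI, 3.13]{SGA}: every line bundle on its punctured
spectrum is trivial. Apply this on a smooth cover splitting the gerbe, at a generic point of the
locus where $\Q$ is not invertible. Since $\Q$ is reflexive, that locus must be empty. The map
$\bL\otimes\Q\to\F$ between reflexive sheaves is an isomorphism in codimension one, hence an
isomorphism.
\end{proof}

\section{Proof of the main theorem in the case $\operatorname{char}k=0$}\label{char0}

\subsection{The Cohen--Macaulay property}
By Propositions \ref{rankone} and \ref{compare}, the reduction of $\bL$ is maximal Cohen--Macaulay
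on $M_U\times_B\dM^\st$ for almost all $k$. This condition is constructible on $\Spec R$, so it
holds over $\CC$. Since $U$ can be taken arbitrarily large, $\bL$ is maximal Cohen--Macaulay on
$M\times_B\dM^\st$. The projection to the smooth stack $\dM^\st$ is flat, so $\bL$ is flat over
$\dM^\st$. This proves Theorem \ref{main}(a).

\subsection{The equivalence}
We follow the plan of \cite{Ar}. The additional points are the control of the boundary strata,
which uses Lemma \ref{kernel}, and the treatment of stabilizers. Everything is restricted to
$B_\el$, and we drop the subscript.

The sheaves $\bL$ and $\bL^\vee=\cHom(\bL,\cO)$ are maximal Cohen--Macaulay on the Gorenstein stack
$M\times_B\dM$. So they are flat over each of the smooth stacks $M$, $\dM$. The canonical bundles
of $M$ and $\dM$ are trivial, and $M\times_B\dM$ is cut out in $M\times\dM$ by $d$ functions. By
Grothendieck duality, the functor $\Psi$ with kernel $\bL^\vee[d]$ is both left and right adjoint
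to $\Phi$. The composition $\Psi\Phi$ has kernel
\[ K=Rp_{13*}\bigl(p_{12}^*\bL^\vee\otimes p_{23}^*\bL\bigr)[d]\qquad\text{on }\dM\times_B\dM ,\]
where $p_{ij}$ are the projections of $\dM\times_BM\times_B\dM$.

By flatness over $M$, the tensor product here has no higher terms and is maximal Cohen--Macaulay.
Its dual is $p_{12}^*\bL\otimes p_{23}^*\bL^\vee$, since both sheaves are reflexive and they agree
in codimension one. The map $p_{13}$ is proper and flat of relative dimension $d$, with trivial
dualizing sheaf. Writing $K^t$ for the transpose of $K$, we obtain
\begin{equation}\label{selfdual}
K\in D^{\leq0},\qquad R\cHom(K,\cO)\cong K^t[-d].
\end{equation}
Let $\Gamma$ be the support of $K$, and let $\delta(b)$ be the dimension of the affine part of
$\dP_b$ (see Appendix \ref{app}).

\begin{Lem}\label{support}
The fibers of both projections $\Gamma_b\to\dM_b$ have dimension at most $\delta(b)$.
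\end{Lem}

\begin{proof}
Take an admissible $\mu$ with trivial class in $\pi_1(G)$. By \eqref{AJ} and Lemma \ref{ext}(a),
there are line bundles $\mathcal A_{\alpha\beta}$ on $\tC^\rs$ such that
\begin{equation}\label{AJbar}
(t_\mu\times\id)^*\bL\cong\bL\otimes z_\mu\otimes\mathcal A_{\alpha\beta}
\qquad\text{on } M^\alpha\times_B\tC^\rs\times_B\dM^\beta .
\end{equation}
Let $(z',z)\in\Gamma_b$, with $z'\in\dM^{\beta'}$ and $z\in\dM^\beta$. By base change, for some
$\alpha$ and $i$ the finite dimensional space $H=H^i(M_b^\alpha,\bL^\vee_{z'}\otimes^L\bL_z)$ is
nonzero. The map $t_\mu$ gives an automorphism of $M_b^\alpha\times\tC_b^\rs$ over $\tC_b^\rs$. So
\eqref{AJbar} yields
\[ H\otimes\cO\cong H\otimes z_\mu\otimes(z'_\mu)^{-1}\otimes\mathcal A_{\alpha\beta}\otimes
\mathcal A_{\alpha\beta'}^{-1}\qquad\text{on }\tC_b^\rs .\]
Taking determinants, we see that the line bundle on the right is torsion.

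Thus the fiber of $\Gamma_b$ over $z'$ is a finite union of closed sets $Z$, indexed by $\alpha$
and $\beta$, on each of which $z_\mu$ is constant up to torsion. If $\ell_1z_1\cong\ell_2z_2$ with
$z_1,z_2\in Z$, then $(\ell_1\ell_2^{-1})_\mu$ is torsion on $\tC^\rs_b$. By Lemma \ref{count}, the
action map $\dP_b\times Z\to\dM_b$ has fibers of dimension at most $\delta(b)$. Since
$\dim\dP_b=\dim\dM_b$, we get $\dim Z\leq\delta(b)$. The other projection is treated in the same
way.
\end{proof}

By Lemmas \ref{support} and \ref{delta}(b) we have $\dim\Gamma\leq2d$. So $\Gamma$ has codimension
at least $d$ in the Gorenstein stack $\dM\times_B\dM$. The dual of a complex in $D^{\leq0}$ with
such a support lies in $D^{\geq d}$. Then \eqref{selfdual} shows that $K$ is a sheaf and that
$\cExt^i(K,\cO)=0$ for $i\neq d$. In other words, $K$ is Cohen--Macaulay of pure dimension $2d$.

We claim that every irreducible component $\Gamma'$ of $\Gamma$ dominates $B$. Let its image have
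codimension $c$, and let $b$ be a general point of the image. Then $\Gamma'_b$ has pure dimension
$d+c$, while $\delta(b)\leq c$. By Lemma \ref{support}, each component of $\Gamma'_b$ dominates a
component of $\dM_b$ under both projections. Since $\dP_b$ is dense in $\dM_b$, a general point of
$\Gamma'_b$ has the form $(z,\ell z)$ with $z,\ell\in\dP_b$. The fiber of $K$ at this point is
$H^d(M_b,\bL_\ell)$. By Serre duality and Lemma \ref{kernel}, it is nonzero for only finitely many
$\ell$. Hence $\dim\Gamma'_b\leq d$ and $c=0$, as claimed.

Let $\Delta\colon\dM\to\dM\times_B\dM$ be the diagonal, a finite morphism. The evaluation map
$\bL^\vee\otimes\bL\to\cO$ followed by the trace gives a morphism
\[ \epsilon\colon K\to\Delta_*\cO .\]
Let $z\in\dP_b$ have automorphism group $Z(\dG)$. The fiber of $\epsilon$ at $(z,z)$ is a
$Z(\dG)$-equivariant map from $\bigoplus_\alpha H^d(M_b^\alpha,\cO)$ to the functions on $Z(\dG)$.
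It is nonzero on each summand, and the weights of the summands run through all characters. So it is
surjective.

The remaining points $z$ form a subset of codimension at least $2$ in $\dM$. For non-regular points
this holds because they are absent over $B_\sm$ and nowhere dense in every fiber. For points with
extra automorphisms it holds because fixed loci of symplectic automorphisms of finite order have
even codimension. So the cokernel of $\epsilon$ has dimension at most $2d-2$.

Over $B_\sm$ we know that $K\cong\Delta_*\cO$, so the surjection $\epsilon$ is an isomorphism
there. By the claim all associated points of $K$ lie over $B_\sm$, so $\epsilon$ is injective. Its
source and target are Cohen--Macaulay of dimension $2d$. Hence its cokernel has depth at least
$2d-1$ at closed points, and must vanish. Thus $\Psi\Phi\cong\id$, and $\Phi$ is fully faithful.

Let $\mathcal V$ be a vector bundle on $M$, and let $\mathcal V'$ be the cone of
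$\Phi\Psi\mathcal V\to\mathcal V$. Then $\Psi\mathcal V'=0$. As $\Psi$ is also a left adjoint, the
map $\mathcal V'\to\Phi\Psi\mathcal V[1]$ is zero, so $\mathcal V'$ is a direct summand of
$\mathcal V$. It vanishes over $B_\sm$, hence it is zero. Vector bundles generate $D^b(\Coh(M))$,
so $\Phi$ is an equivalence.

The kernels of $\Psi\Phi$ and $\Phi\Psi$ are thus the structure sheaves of the diagonals. Since
$\bL$ and $\bL^\vee$ are flat over both factors, this remains true after restriction to any
$b\in B_\el$. Theorem \ref{main}(b) is proved. \qed

\section{End of proof of Theorem \ref{main} in the positive characteristic case}\label{end}

Return to the setting of \S\ref{charp}. The isomorphisms of the two convolution kernels with the
diagonals spread out. So $\bL$ defines an equivalence over $B_\el$ for almost all $k$. We claim
that the integral functor with kernel $\F$ on $M_\el\times_B\Loc_\el$ is also an equivalence. This
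functor and its adjoint commute with flat base change on $B$, so we may work \'etale locally and use
Proposition \ref{compare}.

Both categories are sums of blocks, indexed by a connected component and a character of the center.
The restriction of $\bL$ to $M^\alpha\times_B\dM^\beta$ gives an equivalence of one block with one
block, and kills the others. By Proposition \ref{compare} the same is true for $\F$. By Theorem
\ref{glc}(iii), the weight of $Z(\dG)$ on $\F$ is a bijective function of the component of $\Bun$,
and the weight of $Z(G)$ is a bijective function of the component of $\Loc$. This survives
reduction. So every block on either side occurs exactly once, and the claim follows. Being an
equivalence can be checked after a field extension, so $k$ need not be uncountable.

It remains to make the bound uniform in the curve. Let $\mathcal T$ be the scheme of finite type
over $\mathbb Z$ parametrizing tricanonically embedded smooth curves of genus $g$. Let
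$\mathcal T'\subset\mathcal T$ be an integral closed subscheme dominating $\Spec\mathbb Z$. Embed
its function field in $\CC$ and apply the above, taking $R$ to contain the coordinate ring of an
affine open subset of $\mathcal T'$. By Chevalley's theorem, the assertion of (c) holds at all
geometric points of positive characteristic in a dense open subset of $\mathcal T'$. By Noetherian
induction it can fail only over finitely many primes. \qed

\begin{Rem}
Stability of the $\dG$-Higgs bundle is used in part (a) because Proposition \ref{family} gives a
coherent family only over irreducible local systems. It would be interesting to know whether $\bL$
is Cohen--Macaulay on all of $M\times_B\dM$.
\end{Rem}

\appendix

\section{Singular Hitchin fibers}\label{app}

\subsection{Recollections}
The following facts apply to both $G$ and $\dG$.

The map $h\colon M\to B$ is flat, and its fibers are local complete intersections of pure dimension
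$d$ \cite[\S2.2]{BD}. The stack $\cP$ is smooth over $B$. If $\tC_b$ is reduced, then $\cP_b$ is
dense in $M_b$ \cite[\S4.16]{N}, so $M_b$ is reduced. The stack $M_\el$ is a smooth symplectic
Deligne--Mumford stack, proper over $B_\el$ \cite[\S II.4]{Fa}. It is a quotient of a
quasi-projective scheme by a linear group, so it has enough vector bundles. By Stein factorization,
$M_b^\alpha$ is connected for $b\in B_\el$.

Let $b\in B_\el$, and let $\tC_b^\flat$ be the normalization of $\tC_b$. Then
$\Lie\cP_b=H^1(\tC_b,\ft\otimes\cO)^W$. Up to finite groups, the kernel of
$\cP_b\to\Bun_T(\tC_b^\flat)$ is an affine group of dimension
\begin{equation}\label{deltaf}
\delta(b)=\tfrac12\sum_{x\in C}(d_x-c_x),
\end{equation}
see \cite[\S\S3.7, 4.8, 4.9]{N}. Here $d_x$ is the order of the discriminant at $x$, and $c_x$ is
the codimension in $\ft$ of the fixed space of the local monodromy $w_x\in W$. The inequality
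$d_x\geq c_x$ is local and holds for every reductive group. The number $\delta(b)$ is the same for
$G$ and $\dG$, and it vanishes on $B_\sm$.

Choose a component of $\tC_b^\flat$, with stabilizer $W_b\subset W$. The group $\pi_0(\cP_b)$ is
finite, and its characters form a subgroup of $\check T$ \cite[\S4.10]{N}. The characters which
factor through $\pi_1(G)$ form $Z(\dG)$. Every $\kappa$ in this subgroup is fixed by $W_b$, and the
local monodromies on the chosen component lie in the Weyl group of the subsystem
$\Theta_\kappa=\{\theta\in\Theta:\theta(\kappa)=1\}$. Here $\Theta\subset\Lambda$ is the set of
coroots.

\subsection{Fibers in small codimension}

\begin{Lem}\label{delta}
\begin{enumerate}
\item[(a)] The complement of $B_\el$ has codimension at least $3$. The cameral curve is reduced
over $B_\el$ and over the generic points of the complement.
\item[(b)] The locus in $B_\el$ where $\delta\geq i$ has codimension at least $i$.
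\item[(c)] If $b\in B_\el$ and $\delta(b)\leq1$, then every $M_b^\alpha$ is integral.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The Hitchin base of a maximal Levi subgroup $L$ is an affine space of dimension
$(g-1)\dim L+1$, finite over $B$. Our assumption on $g$ gives $(g-1)(\dim G-\dim L)\geq4$. This
base contains the image of $H^0(\omega)\otimes\ft^*$, so its general point has a reduced cameral
curve.

Suppose a component of $\tC_b$ is not reduced. Its pointwise stabilizer is a parabolic subgroup
$W_I\neq1$. Its setwise stabilizer is $W_I\rtimes W'$, where $W'$ preserves a set $I$ of simple
roots of $W_I$. The quotient of the reduced component by $W'$ maps isomorphically to $C$. As $W'$
fixes the sum of the roots in $I$, it lies in the Weyl group of a proper Levi subgroup. So
$b\notin B_\el$.

(b) This argument is due to Ng\^o \cite{N2}. The symplectic form identifies $\Lie\cP_b$ with
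$T_b^*B$, acting by Hamiltonian vector fields. By Borel's theorem, the connected affine part of
$\cP_b$ fixes a point $m$ of the coarse space of $M_b$. Hence $dh$ has rank at most $d-\delta(b)$
at $m$. By generic smoothness, the locus where $dh$ has rank at most $d-i$ has image of dimension
at most $d-i$.

(c) It suffices to show that $\pi_0(\cP_b)=\pi_1(G)$. Otherwise there is a noncentral $\kappa$ as
above, and $e=|\Theta\setminus\Theta_\kappa|\geq2$. The product of the coroots outside
$\Theta_\kappa$ is $W_b$-invariant, so it defines a nonzero section $\rho$ of $\omega^e$. Near each
$x$, the section $b$ lifts to the quotient of $\ft^*\otimes\omega$ by the Weyl group of
$\Theta_\kappa$. The local inequality for $\Theta_\kappa$ reads
$d_x-\operatorname{ord}_x\rho\geq c_x$. Then \eqref{deltaf} gives $\delta(b)\geq e(g-1)\geq2$.
\end{proof}

\begin{Lem}\label{ext}
\begin{enumerate}
\item[(a)] Let $S$ be a smooth Deligne--Mumford stack, flat over $B_\el$. Let $X$ be a fiber
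product over $B$ of $S$ and several connected components of $M$ and $\dM$. Then $X$ is normal. Two
reflexive sheaves of rank one on $X$ which are isomorphic over a dense open substack of $S$ differ
by a line bundle pulled back from $S$.
\item[(b)] The stack $M\times_B\dM$ is a normal local complete intersection. Its singular points
over $B\setminus B_\el$ form a subset of codimension at least $4$. The line bundle $\cL$ has a
reflexive extension to it, unique up to isomorphism.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The map $X\to S$ is flat, its fibers are reduced local complete intersections, and its general
fiber is smooth. So $X$ is normal. The two sheaves differ by a Weil divisor which does not dominate
any component of $S$. By Lemma \ref{delta}(b),(c), the fibers over points of codimension one in $S$
are integral. So this divisor is pulled back from a divisor on $S$, which is Cartier.

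(b) A point of codimension at most $3$ over $B\setminus B_\el$ is a generic point of the fiber over
a generic point of $B\setminus B_\el$. By Lemma \ref{delta}(a) it lies in $\cP\times_B\dP$, so it
is smooth. Together with (a), this proves the first two assertions. Over $B_\el$, the double dual
of any coherent extension of $\cL$ is reflexive. It is unique by (a), because $\Pic(B_\el)=0$. It
extends uniquely over the rest of $B$ by direct image.
\end{proof}

\subsection{Nondegeneracy of the pairing}

\begin{Lem}\label{count}
Let $b\in B_\el$, let $\mu$ be admissible, and let $O\subset\tC_b^\rs$ be open and dense. The
elements $\ell\in\dP_b$ for which $\ell_\mu|_O$ is torsion lie in a countable union of closed
subsets of dimension $\delta(b)$.
\end{Lem}

\begin{proof}
The line bundles on $\tC_b^\flat$ which are torsion on $O$ form a countable group. By
$W$-equivariance, $\ell_\mu$ determines all $\ell_{w\mu}$. The set $W\mu$ generates a subgroup of
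finite index in $\Lambda$. So there are only countably many possibilities for the $\check T$-bundle
induced by $\ell$ on $\tC_b^\flat$.
\end{proof}

\begin{Lem}\label{kernel}
Let $b\in B_\el$. Then $\ell\mapsto\bL_\ell$ is a homomorphism from $\dP_b$ to $\Pic(M_b)$, and
$H^0(M_b,\bL_\ell)\neq0$ for only finitely many $\ell$.
\end{Lem}

\begin{proof}
The sheaf $\bL$ is invertible on the smooth stack $M_\el\times_B\dP$. Multiplicativity follows from
Lemma \ref{ext}(a) with $S=\dP\times_{B_\el}\dP$. Since $\pi_0(\dP_b)$ is finite, $\bL_\ell$ is
numerically trivial. A nonzero section of it on the reduced connected proper stack $M_b^\alpha$
therefore vanishes nowhere. So it is enough to show that $\dP_b\to\Pic(M_b^\alpha)$ has finite
kernel. We prove that its differential $\Lie\dP_b\to H^1(M_b^\alpha,\cO)$ is injective.

These differentials come from a map $\Lie\dP\to R^1h_*\cO_{M^\alpha}$ of sheaves on $B_\el$. The
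action of $\cP$ identifies $\omega_{M/B}$ with $h^*(\det\Lie\cP)^{-1}$ on the regular locus, hence
everywhere, as the complement has codimension at least $2$. An invariant form $\ft\cong\ft^*$
identifies $\Lie\cP$ with $\Lie\dP$. Using the cup product and the trace, we get a composition
\[ \det\Lie\dP\to R^dh_*\cO_{M^\alpha}\to\det\Lie\cP\cong\det\Lie\dP ,\]
that is, a regular function $f$ on $B_\el$. By duality of abelian varieties, $f$ has no zeros on
$B_\sm$.

Rescaling the Higgs field preserves the cameral curve as a $W$-cover of $C$. It also preserves the
Picard stacks, their actions and the duality \eqref{AJ}. So $f$ is $\Gm$-invariant. By Lemma
\ref{delta}(a) it extends to $B$, where $\Gm$ acts with positive weights. Hence $f$ is a nonzero
constant. Thus for every $b\in B_\el$ the images of a basis of $\Lie\dP_b$ have nonzero product in
$H^d(M_b^\alpha,\cO)$, and so they are linearly independent.
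\end{proof}

\begin{thebibliography}{MRV}

\bibitem[Ar]{Ar} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane
singularities}, J. Algebraic Geom. 22 (2013).

\bibitem[AF]{AF} D.~Arinkin, R.~Fedorov, \emph{Partial Fourier--Mukai transform for integrable
systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and
Hecke eigensheaves}, preprint.

\bibitem[BB]{BB} R.~Bezrukavnikov, A.~Braverman, \emph{Geometric Langlands correspondence for
$\D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).

\bibitem[BK]{BK} R.~Bezrukavnikov, D.~Kaledin, \emph{McKay equivalence for symplectic resolutions
of quotient singularities}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[BT]{BT} R.~Bezrukavnikov, R.~Travkin, \emph{Quantization of Hitchin integrable system via
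positive characteristic}, with an appendix by R.~Bezrukavnikov, T.-H.~Chen and X.~Zhu, arXiv (2016).

\bibitem[Bi]{Bi} T.~Bitoun, \emph{On the $p$-supports of a holonomic $\D$-module}, Invent. Math.
215 (2019).

\bibitem[CZ1]{CZ1} T.-H.~Chen, X.~Zhu, \emph{Non-abelian Hodge theory for algebraic curves in
characteristic $p$}, Geom. Funct. Anal. 25 (2015).

\bibitem[CZ2]{CZ2} T.-H.~Chen, X.~Zhu, \emph{Geometric Langlands in prime characteristic}, Compos.
Math. 153 (2017).

\bibitem[DP]{DP} R.~Donagi, T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math.
189 (2012).

\bibitem[DG]{DG} V.~Drinfeld, D.~Gaitsgory, \emph{On some finiteness questions for algebraic
stacks}, Geom. Funct. Anal. 23 (2013); \emph{Compact generation of the category of D-modules on the
stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, \emph{Non-vanishing of geometric Whittaker
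coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic
Geom. 2 (1993).

\bibitem[FHR]{FHR} E.~Franco, R.~Hanson, J.~Ruano, \emph{Fourier--Mukai transform for fine
compactified Prym varieties}, preprint.

\bibitem[GLC]{GLC} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory,
K.~Lin, S.~Raskin, N.~Rozenblyum (in various combinations), \emph{Proof of the geometric Langlands
conjecture I--V}, arXiv (2024). Part I is arXiv:2405.03599.

\bibitem[Gr]{Gr} M.~Groechenig, \emph{Moduli of flat connections in positive characteristic}, Math.
Res. Lett. 23 (2016).

\bibitem[GS]{GS} M.~Groechenig, S.~Shen, \emph{Complex K-theory of moduli spaces of Higgs bundles},
arXiv (2022).

\bibitem[SGA]{SGA} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et
th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2), North-Holland, 1968.

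\bibitem[HT]{HT} T.~Hausel, M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin
system}, Invent. Math. 153 (2003).

\bibitem[HZ]{HZ} A.~Fernandez Herrero, S.~Zhang, \emph{Semistable Non Abelian Hodge theorem in
positive characteristic}, arXiv:2310.09923.

\bibitem[Li]{Li} M.~Li, \emph{The Poincar\'e line bundle and autoduality of Hitchin fibers},
arXiv:2005.01396.

\bibitem[MRV]{MRV} M.~Melo, A.~Rapagnetta, F.~Viviani, \emph{Fourier--Mukai and autoduality for
compactified Jacobians, II}, Geom. Topol. 23 (2019).

\bibitem[NY]{NY} D.~Nadler, Z.~Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J.
Math. 232 (2019).

\bibitem[N]{N} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math.
IH\'ES 111 (2010).

\bibitem[N2]{N2} B.~C.~Ng\^o, \emph{Decomposition theorem and abelian fibration}, in: On the
stabilization of the trace formula, International Press, 2011.

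\bibitem[PT]{PT} T.~P\u{a}durariu, Y.~Toda, \emph{The Dolbeault geometric Langlands conjecture via
limit categories}, arXiv (2025).

\bibitem[Si]{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth
projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem[T1]{T1} Y.~Toda, \emph{A proof of Dolbeault geometric Langlands for $GL_2$ with reduced
spectral curves}, arXiv:2602.09359.

\bibitem[T2]{T2} Y.~Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups
beyond the elliptic locus}, arXiv:2606.28878.

\end{thebibliography}

\end{document}
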